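# Centers of cyclotomic quiver Hecke algebras and a Hikita isomorphism in all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the center conjecture for cyclotomic quiver Hecke (KLR) algebras: the center consists of the symmetric polynomials in the dots. The Cartan type, the parameters and the commutative ground ring are arbitrary. We also identify the center with the ring of functions on the torus-fixed subscheme of a Coulomb branch. It follows that graded cyclotomic quiver Hecke algebras over a field are indecomposable, and that the Hikita conjecture for quivers without loops holds over $\mathbb Z$.

## 1. Introduction

Hikita's conjecture identifies the cohomology of a Nakajima quiver variety with the functions on the torus-fixed subscheme of the dual Coulomb branch. Varagnolo and Vasserot [VV] look for a version in non-symmetric Cartan type, where there is no quiver variety. They construct geometric substitutes and find that Kirwan surjectivity fails for them in types $B_2$ and $G_2$.

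There is also an algebraic substitute for the cohomology ring, defined in every type and over every ring: the center of the cyclotomic quiver Hecke algebra. For this substitute, Kirwan surjectivity is the *center conjecture* (see [SVV], [HL]). We prove this conjecture together with a Hikita isomorphism.

### 1.1 Results

Let $\mathbf k$ be a commutative ring. Call a polynomial in one variable *monic* if its leading coefficient is a unit. Call $P(u,v)$ *bimonic* if its leading coefficient in each variable is a unit of $\mathbf k$.

Fix a finite set $I$ of colors, monic polynomials $a_i(u)$, and bimonic polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ for $i\ne j$. The usual data attached to a symmetrizable Cartan matrix and a dominant weight $\Lambda$ have this form. Fix $\alpha\in\mathbb NI$ of height $n\ge1$. With $\nu$ running over the words of weight $\alpha$, put
$$\mathcal P=\bigoplus_\nu\mathbf k[x_1,\dots,x_n]e(\nu),\qquad S=\mathcal P^{\mathfrak S_n},\qquad \mathcal F=\mathcal P[(x_k-x_l)^{-1}:k\neq l].$$

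Choose bimonic $P_{ij}$ with $Q_{ij}(u,v)=P_{ij}(u,v)P_{ji}(v,u)$; one factor may be $1$. Set $P_{ii}=1$. Define $b_k,p_{kl},d_{kl}\in\mathcal P$ by their components at $\nu$:
$$b_k=a_{\nu_k}(x_k),\qquad p_{kl}=P_{\nu_k\nu_l}(x_k,x_l),\qquad d_{kl}=\begin{cases}x_k-x_l&\nu_k=\nu_l,\\1&\nu_k\ne\nu_l,\end{cases}$$
and put $c_{kl}=p_{kl}/d_{kl}$.

Let $R_\alpha\supset\mathcal P$ be the quiver Hecke algebra [KL, Ro]. Its center is $S$, and its cyclotomic quotient is $R^\Lambda_\alpha=R_\alpha/R_\alpha b_1R_\alpha$.

For $\lambda\in\mathbb Z^n$, with stabilizer $\mathfrak S_\lambda$, and $h\in\mathcal P^{\mathfrak S_\lambda}$, define elements of $\mathcal F[X_1^{\pm1},\dots,X_n^{\pm1}]$ by
$$r^\lambda=X^\lambda\prod_kb_k^{\lambda_k^+}\prod_{k\ne l}c_{kl}^{(\lambda_k-\lambda_l)^+},\qquad M_\lambda(h)=\sum_{w\in\mathfrak S_n/\mathfrak S_\lambda}w(hr^\lambda).$$
Here $m^+=\max(m,0)$. Write $1_K$ for the indicator vector of a set $K$. The *Coulomb algebra* $A$ is the $S$-algebra generated by the *minuscule generators* $M_{\pm1_K}(h)$, $K\neq\emptyset$. It is graded by total degree in $X$.

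Let $\mathfrak a$ be the ideal generated by the minuscule generators, or equivalently by all homogeneous elements of nonzero degree. Then $B=A/\mathfrak a$ is the ring of functions on the $\mathbb G_m$-fixed subscheme of $\operatorname{Spec}A$. It is a quotient of $S$. For example, if $n=1$ then $A=\mathbf k[x,y,z]/(yz-a_i(x))$ and $B=\mathbf k[x]/(a_i)$.

We write $Z(R)$ for the center of an algebra and $\operatorname{Tr}(R)=R/[R,R]$ for its cocenter.

**Theorem A.** *For all $\mathbf k$, $Q_{ij}$, $a_i$ and $\alpha$ as above:*

1. *The map $S\to Z(R^\Lambda_\alpha)$ is surjective.*
2. *It induces an isomorphism $B\cong Z(R^\Lambda_\alpha)$.*
3. *The $\mathbf k$-modules $Z(R^\Lambda_\alpha)$ and $\operatorname{Tr}(R^\Lambda_\alpha)$ are finitely generated and projective, and they commute with base change.*

**Corollary B.** *Let $R^\Lambda_\alpha\neq0$ be a graded cyclotomic quiver Hecke algebra of symmetrizable type over a field. Then it is indecomposable. The graded dimension of its center is independent of the field and of the homogeneous polynomials $Q_{ij}$.*

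Now take a finite quiver without loops. Let $\mathfrak M$ be its Nakajima variety for dimension vector $\alpha$, framing $\Lambda$ and determinant stability. Let a torus $F$ act on the arrows and framing spaces with weights $t_h$ and $z_{is}$. Take
$$\mathbf k=H^*_F(\mathrm{pt};\mathbb Z),\qquad P_{ij}=\prod_{h:i\to j}(v-u+t_h),\qquad a_i=\prod_s(z_{is}-u).$$

**Corollary C.** *In this case $A$ is the Coulomb branch algebra of [BFN] with integer coefficients, and there are isomorphisms of $S$-algebras*
$$B\;\cong\;H^*_F(\mathfrak M;\mathbb Z)\;\cong\;Z(R^\Lambda_\alpha).$$

In non-symmetric type, $A$ is the center of a cylindrical version of $R_\alpha$ (Proposition 2.3). It is not the Nakajima–Weekes algebra [NW] used in [VV], and we make no claim about the kernels of the non-symmetric comparison maps of [VV].

### 1.2 Previous results

The center conjecture was known in the following cases:

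- degenerate cyclotomic Hecke algebras (Brundan [Br]);
- level one Hecke algebras (Francis–Graham [FG]);
- finite ADE type in characteristic $0$ (Shan–Varagnolo–Vasserot [SVV], Webster [W1]);
- multiplicity-free $\alpha$ (Hu–Lin [HL]);
- type $A^{(1)}_{e-1}$ in characteristic $p$, when $p=0$, $p\nmid e$ or $p=e$ (Hu–Mathas–Shi–Webster [HMSW]).

For quivers without loops and any field, [HMSW] also identifies $H^*(\mathfrak M)$ with the image of $S$ in the center. Indecomposability in general type is posed as an open problem in [SVV].

After the cases treated in [Hi, KTWWY, DK], the equivariant Hikita conjecture for all quivers was proved over $\mathbb C$ in [OA]. Quantized comparison maps over $\mathbb C$ are constructed in [BT, VV].

### 1.3 Method

We add a loop with parameter $t$ at each vertex. At $t=0$ we find spanning sets for $B$ and for the cocenter, indexed by the same set. We then show that a residue trace pairs them, to leading order in $t$, by an invertible matrix. Finally we remove the loops by localization.

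Adding and removing loops, and bounding $B$ by multipartitions, cut products and a reachability count, are ideas from [OA]. There the bound is compared over $\mathbb C$ with Betti numbers of quiver varieties. The pairing with the cocenter is what removes the need for geometry and for characteristic zero. For one color, our degeneration is the one used by Brundan [Br]. The proof of Theorem A uses none of the results in §1.2.

## 2. Algebras in a skew group ring

A bimonic polynomial is a unit or has the form $cu^d+c'v^{d'}+\sum_{p<d,\,q<d'}c_{pq}u^pv^q$ with $c,c'$ units. So every datum $(P_{ij},a_i)$ is a specialization of a universal one, defined over a polynomial ring over $\mathbb Z$ with some variables inverted. **In §§2–7, $\mathbf k$ is this universal ring.**

This section treats two cases at once. The *plain* case is the one above. In the *deformed* case the ground ring is $\mathbf k[t]$ and $P_{ii}=u-v+t$; the definitions of $c_{kl},r^\lambda,A,B$ are otherwise unchanged. In both cases the components of $\mathcal P$ are factorial, and all $b_k$ and $p_{kl}$ are coprime to all differences $x_{k'}-x_{l'}$.

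Let $\widehat{\mathfrak S}_n$ be the group of bijections $w$ of $\mathbb Z$ with $w(k+n)=w(k)+n$. It contains the simple reflections $s_k$ ($k\in\mathbb Z/n$, $n\geq2$), the rotation $\sigma(k)=k-1$, and the translations $X^\lambda(k)=k-n\lambda_k$. It acts on $\mathcal F$ through $\mathfrak S_n$. Subscripts are read modulo $n$.

Let $\operatorname{Inv}(w)$ be the set of pairs $k<l$ with $w(k)>w(l)$, modulo simultaneous translation by $n$. Its size is the length $\ell(w)$. Put $p_w=\prod_{(k,l)\in\operatorname{Inv}(w)}p_{lk}$, and define $d_w,c_w$ in the same way. For $w\in\mathfrak S_nX^\lambda$ put $b_w=\prod_kb_k^{\lambda_k^+}$. Counting inversions gives
$$r^\lambda=X^\lambda\, b_{X^\lambda}\,c_{X^\lambda}.\tag{2.1}$$

Write elements of $\widehat{\mathfrak S}_n\ltimes\mathcal F$ as $h=\sum_wwh_w$. Put
$$\epsilon_k=\sum_{\nu_k=\nu_{k+1}}e(\nu),\qquad \partial_k=d_{k,k+1}^{-1}(s_k-\epsilon_k).$$
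Let $\mathcal N$ be the algebra generated by $\mathcal P$, $\sigma^{\pm1}$ and the $\partial_k$. It contains $\widehat{\mathfrak S}_n$. The $\partial_k$ satisfy the braid relations, $\partial_k^2=1-\epsilon_k$, and $\mathcal P\partial_k\subset\partial_k\mathcal P+\mathcal P$. Hence reduced expressions give a right $\mathcal P$-basis of $\mathcal N$ of the form $\partial_w=wd_w^{-1}+(\text{shorter terms})$.

In the spirit of [GKV], define
$$\widehat H=\{h\in\mathcal N: h_w\in p_w\mathcal F\ \ \forall w\},\qquad \mathring H=\{h\in\mathcal N:h_w\in b_wp_w\mathcal F\ \ \forall w\}.$$
These are algebras, because $p_{vw}$ divides $w^{-1}(p_v)p_w$, and likewise for $b$. They are versions of the cylindrical algebras of [W2]. Let $H$ consist of the elements of $\widehat H$ supported on $\mathfrak S_n$, and put
$$J=Hb_1H,\qquad \bar H=H/J.$$

The algebra $\widehat H$ contains
$$\tau_k=c_{k,k+1}s_k-t\,\epsilon_k/d_{k,k+1},\tag{2.2}$$
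where $t$ is read as $1$ in the plain case. Indeed, $\tau_k=p_{k,k+1}\partial_k$ in the plain case and $\tau_k=p_{k,k+1}\partial_k+\epsilon_k$ in the deformed case. A reduced expression of $w$ gives an element $\tau_w=wc_w+(\text{shorter terms})$.

**Lemma 2.1.**

(a) *If $w$ has maximal length in the support of $h\in\widehat H$, then $h_w\in c_w\mathcal P$. If moreover $h\in\mathring H$, then $h_w\in b_wc_w\mathcal P$.*

(b) *We have $H=\bigoplus_{w\in\mathfrak S_n}\tau_w\mathcal P$ and $\widehat HJ\cap H=J$.*

(c) *An element of $\mathring H$ supported on $\mathfrak S_n\sigma^m\mathfrak S_n$, with $1\le m\le n$, lies in $\widehat HJ$.*

*Proof.* The basis $\partial_w$ gives $h_w\in d_w^{-1}\mathcal P$. Coprimality then gives (a).

By subtracting leading terms, any family in $\widehat H$ with leading terms $wc_w$ is a right $\mathcal P$-basis. The same holds for $H$. Apply this to the products $\tau_v\tau_u$, with $u\in\mathfrak S_n$ and $v$ minimal in $v\mathfrak S_n$. We see that $\widehat H$ is a free right $H$-module with a basis containing $1$. This proves (b).

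For (c), write each $w$ in the double coset as $w'\sigma^mw''$ with $w',w''\in\mathfrak S_n$ and lengths adding. The element $\tau_{w'}\sigma^mb_1\cdots b_m\tau_{w''}$ lies in $\mathring H\cap\widehat HJ$, is supported on the double coset, and has leading term $wb_wc_w$. Subtract leading terms again. ∎

In the plain case, (2.2) is the standard faithful polynomial representation of $R_\alpha$ [KL, Ro]. Thus $H=R_\alpha$ and $\bar H=R^\Lambda_\alpha$.

Put $\Delta=\prod_{k<l}d_{kl}$. For a fixed word $\nu$, write $\mathcal P_\nu=\mathcal Pe(\nu)$ and let $W$ be the stabilizer of $\nu$. Taking the component at $\nu$ identifies $\mathfrak S_n$-invariants with $W$-invariants.

**Lemma 2.2.** *Every coefficient of an element of $H$ lies in $\Delta^{-1}\mathcal P$. Moreover, $A\subset\mathring H$.*

*Proof.* The elements of $e(\nu)\mathcal Ne(\nu)$ supported on $W$ form the nil-Hecke algebra of $W$. This algebra is $\operatorname{End}_S(\mathcal P_\nu)=\mathcal P_\nu D\mathcal P_\nu$, where $D=\sum_{w\in W}w\Delta^{-1}e(\nu)$. For $h\in H$ and $w\in\mathfrak S_n$, it contains $w^{-1}e(w\nu)he(\nu)$. This gives the first claim.

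For $y\in\mathcal P_\nu[X^{\pm1}]$, put $D(y)=\sum_{w\in W}w(y/\Delta)$. Then $DyD=D(y)D$. Since $e(\nu)\in\mathcal P_\nu D\mathcal P_\nu$, we get $D(y)\in\mathcal N$.

The $\nu$-component of a minuscule generator is a sum of terms
$$\sum_{w\in W/W_\lambda}w(hX^\lambda\Delta_\lambda/\Delta).$$
Here $h\in\mathcal P_\nu^{W_\lambda}$, and $\Delta_\lambda$ is the subproduct of $\Delta$ over pairs with $\lambda_k=\lambda_l$. Choose a polynomial $g$ with $\sum_{w\in W_\lambda}w(g/\Delta_\lambda)=1$. The displayed term is then $D(ghX^\lambda)$. So $A\subset\mathcal N$, and (2.1) gives $A\subset\mathring H$. ∎

**Proposition 2.3.** *The algebra $A$ is the center of $\mathring H$. It has a basis of elements $M_\lambda(h)+(\text{shorter terms})$, where $\lambda$ is dominant and $h$ runs over a basis of $\mathcal P^{\mathfrak S_\lambda}$. The algebras $A$ and $B$ commute with base change.*

*Proof.* We use the level-set argument of [BFN, Wk]. Write a dominant $\lambda$ as the sum of the nonzero vectors $\lambda^{(j)}$ among $1_{\{\lambda_k\ge m\}}$ and $-1_{\{\lambda_k\le-m\}}$, $m\geq 1$. Then $r^\lambda=\prod_j r^{\lambda^{(j)}}$.

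For dominant $\mu$, the length $\ell(X^\mu)$ is the pairing of $\mu$ with the strictly dominant vector $(n-1,n-3,\dots,1-n)$. Therefore
$$\prod_jM_{\lambda^{(j)}}(h_j)=M_\lambda\Big(\prod_jh_j\Big)+(\text{shorter terms}).$$
The rings $\mathcal P^{\mathfrak S_{\lambda^{(j)}}}$ and $S$ generate $\mathcal P^{\mathfrak S_\lambda}$. This is because the elementary symmetric functions of a difference of nested sets are integer polynomials in those of the two sets. So $A$ contains elements with all the stated leading terms.

The center of $\mathring H$ is $\mathring H\cap\mathcal F[X^{\pm1}]^{\mathfrak S_n}$. By Lemma 2.1(a) and (2.1), it is spanned by these elements. Thus it equals $A$.

After any base change, $r^\lambda$ remains a non-zero-divisor, so the basis remains independent in $\mathcal F[X^{\pm1}]$. The rings $\mathcal P^{\mathfrak S_\lambda}$ also commute with base change. This proves the last claim. ∎

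**Proposition 2.4.** *The map $S\to\bar H$ factors through $B$. Both $B$ and $\bar H$ are finitely generated modules over the ground ring.*

*Proof.* An element $f\in S\cap\mathfrak a$ is an $S$-linear combination of nonempty monomials of degree zero in the minuscule generators. Each monomial contains a generator $M_{1_K}(h)$ of positive degree, and this generator lies in $\widehat HJ$ by Lemma 2.1(c). As $A\subset \widehat H$ is commutative, $f\in\widehat HJ\cap H=J$.

Since $H$ is finite over $S$, it remains to show that $B$ is finite. Fix $\nu$. A basis of $\mathcal P_\nu$ over $S$ is linearly independent over all $W$-invariant rational functions of $x$ and $X$. Hence $\mathcal P_\nu\otimes_SA=\mathcal P_\nu A$.

For $K\ne\emptyset$, the ideal $\mathcal P_\nu\mathfrak a$ contains $\sum_{w\in W/W_K}f\,w(hr^{\pm1_K})$ for all $f\otimes h\in\mathcal P_\nu\otimes\mathcal P_\nu^{W_K}$. Apply this, by linearity, to
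$$\prod_{k\in K,\ l\notin K,\ \nu_k=\nu_l}(1\otimes x_k-x_l\otimes1).$$
Only the identity coset contributes. So $\mathcal P_\nu\mathfrak a$ contains both elements $r^{\pm1_K}\prod_{k\in K,l\notin K}d_{kl}$. It therefore contains their product, which up to sign is
$$\prod_{k\in K}b_k\prod_{k\in K,\ l\notin K}p_{kl}p_{lk}.\tag{2.3}$$

Consider a quotient domain of $\mathcal P_\nu\otimes_SB$, and let $K$ be the set of $k$ for which $x_k$ is not integral over the ground ring. If $K\neq\emptyset$, some factor of (2.3) vanishes. This makes some $x_k$ with $k\in K$ integral, a contradiction. Thus the noetherian ring $\mathcal P_\nu\otimes_SB$ is finite modulo each minimal prime, hence finite. So is its direct summand $B$. ∎

## 3. A residue trace

**In §§3–6 we work in the deformed case.** A subscript $0$ denotes reduction modulo $t$.

Consider fractions whose denominators are products of monic polynomials in one variable and bimonic polynomials in two variables. Define $\operatorname{Res}$ by taking the coefficient of $x_n^{-1}$ in the expansion at $x_n=\infty$, and then doing the same for $x_{n-1},\dots,x_1$. After each step, the denominator consists of the factors not involving the eliminated variables. This operation commutes with base change and has three elementary properties.

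- **(Res 1)** If no factor of the denominator has $x_k$ as its last variable, the residue is zero.
- **(Res 2)** If no factor of the denominator involves both $x_k$ and $x_{k+1}$, interchanging these variables does not change the residue.
- **(Res 3)** For each $k$, let $F_k$ be a product of units and of such factors with last variable $x_k$. Then $\mathbf k[x]/(F_1,\dots,F_n)$ is free on the monomials $x^m$ with $m_k<\deg_{x_k}F_k$, and $\operatorname{Res}(fg/F_1\cdots F_n)$ is a perfect pairing on it.

The first two follow by first eliminating the later variables. The third follows by iterating the one-variable case.

By analogy with Opdam's formula for affine Hecke algebras [Op], put
$$\omega=\Big(\prod_kb_k\prod_{k\ne l}c_{kl}\Big)^{-1},\qquad \operatorname{tr}(h)=\sum_\nu\operatorname{Res}\big(h_1\,\omega\, e(\nu)\big)\in\mathbf k[t].$$
Let $O=(1+t\mathbf k[t])^{-1}\mathbf k[t]$. Then $t$ lies in the Jacobson radical of $O$, and $O/tO=\mathbf k$.

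**Proposition 3.1.** *The map $\operatorname{tr}$ descends to a trace on $\bar H$. The module $\bar H\otimes O$ is free over $O$, and $(y,z)\mapsto\operatorname{tr}(yz)$ is a perfect pairing on it.*

*Proof.* Clearly $\operatorname{tr}(fh)=\operatorname{tr}(hf)$ for $f\in\mathcal P$. For $s=s_k$, $1\le k<n$, we have
$$(\tau_kh-h\tau_k)_1\,\omega=\Phi-s(\Phi),\qquad \Phi=c_{k,k+1}h_s\,\omega.$$
By Lemma 2.2 and coprimality, $h_s\in p_{k+1,k}\Delta^{-1}\mathcal P$. So $\Phi$ has no denominator factor involving both $x_k$ and $x_{k+1}$. By (Res 2), $\operatorname{tr}$ is a trace. By (Res 1), $\operatorname{tr}(hb_1)=0$, so it kills $J$.

By Lemma 2.1(b), $H_0$ embeds in $\mathfrak S_n\ltimes\mathcal P_0$, with $\tau_w=wc_w$. Consequently, in $H_0$,
$$\tau_v\tau_u=\tau_{vu}\prod_{(k,l)\in\operatorname{Inv}(u)\setminus\operatorname{Inv}(vu)}c_{kl}c_{lk}.$$
Let $u$ move position $l$ to the front, preserving the order of the other positions. Then
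$$\tau_{wu^{-1}}b_1\tau_u=\tau_wF_{w,l},\qquad F_{w,l}=b_l\prod_{k<l,\ w(k)<w(l)}c_{kl}c_{lk}.$$
Thus $\bar H_0$ is spanned by the elements $\tau_wx^me(\nu)$ with $m_l<\deg_{x_l}F_{w,l}e(\nu)$.

For $f,g\in\mathbf k[x]e(\nu)$, the value $\operatorname{tr}_0(g\tau_{v^{-1}}\tau_wf)$ is zero if $v\ne w$, and is $\operatorname{Res}(fg/\prod_lF_{w,l})$ if $v=w$. By (Res 3), our spanning family pairs with the family $x^me(\nu)\tau_{w^{-1}}$ by an invertible matrix. Lift both families to $\bar H\otimes O$. The first still spans, by Nakayama's lemma, and the matrix is still invertible. The claims follow. ∎

## 4. A combinatorial duality

Let $U$ be a finite set whose elements have *types* in $\{1,\dots,T\}$. Let $G$ be the group of type-preserving permutations, acting on $\mathbf k[u]=\mathbf k[u_k:k\in U]$. Adjoin a *root* $0\notin U$.

Suppose we are given monic polynomials $q_{0k}(u_k)$ and bimonic polynomials $q_{jk}=q_{kj}\in\mathbf k[u_j,u_k]$. Assume that $G$ permutes them compatibly with their indices, and that $q_{jk}=1$ when $j,k$ have the same type. Let $q$ be the product of all of them, over unordered pairs in $U\cup\{0\}$. For $K\subset U$ and a subgroup $G'\subset G$, put
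$$q_K=\prod_{k\in K}\ \prod_{j\in(U\cup\{0\})\setminus K}q_{jk},\qquad \operatorname{Sym}_{G'}(f)=\sum_{w\in G/G'}w(f)\quad(f\in\mathbf k[u]^{G'}).$$

Let $\mathcal D$ be the quotient of $\mathbf k[u]^G$ by the span of all $\operatorname{Sym}_{G_K}(q_Kh)$. Here $K\ne\emptyset$, $G_K$ is its stabilizer, and $h\in\mathbf k[u]^{G_K}$.

Let $\mathcal C$ be the module generated by symbols $[g,\prec]$, linear in $g\in\mathbf k[u]$, with $\prec$ a total order on $U$. The relations are:

- **(C1)** $[wg,w{\prec}]=[g,\prec]$ for $w\in G$.
- **(C2)** $[q_{0k}g,\prec]=0$ if $k$ is first.
- **(C3)** $[q_{jk}g,\prec]=[q_{jk}g,\prec']$ if the orders differ by interchanging the neighbors $j,k$.

Put $\langle f;g,\prec\rangle=\operatorname{Res}_\prec(fg/q)$, where the variables are ordered by $\prec$.

**Lemma 4.1.** *There are a finite set $\Xi$, elements $f_\xi\in\mathbf k[u]^G$ spanning $\mathcal D$, and symbols $[g_\xi,\prec_\xi]$ spanning $\mathcal C$, such that the matrix $\big(\langle f_\eta;g_\xi,\prec_\xi\rangle\big)_{\eta,\xi\in\Xi}$ is invertible over $\mathbf k$.*

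The index set is a $G$-equivariant variant of the parking functions of [PS].

*Proof.* A *level function* is a map $\gamma:U\to\mathbb Z_{>0}$ with $\gamma(k)$ congruent modulo $T$ to the type of $k$. Put $\gamma(0)=0$ and
$$F^\gamma_k=\prod_{j:\ 0<\gamma(k)-\gamma(j)\le T}q_{jk},\qquad m_\gamma=\prod_{j,k:\ \gamma(k)-\gamma(j)>T}q_{jk}.$$
Then $q=m_\gamma\prod_kF_k^\gamma$. The function $\gamma$ orders $U$ up to ties. Tied elements have the same type, so their order affects neither symbols nor residues. We write $[g,\gamma]$ and $\langle f;g,\gamma\rangle$.

The ring $E_\gamma=\mathbf k[u]/(F^\gamma_k:k\in U)$ has a basis of *standard monomials* $u^p$, with $p_k<\deg_{u_k}F_k^\gamma$. The stabilizer $G_\gamma$ permutes this basis.

If $\max\gamma>T|U|$, the values of $\gamma$ on $U\cup\{0\}$ have a gap larger than $T$. Then some $F^\gamma_k$ equals $1$, and $E_\gamma=0$. So the set $\Xi$ of $G$-orbits of pairs $(\gamma,u^p)$, with $u^p$ standard, is finite. Put
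$$f_\xi=\sum_{(\gamma,u^p)\in\xi}m_\gamma u^p,\qquad [g_\xi,\prec_\xi]=[u^p,\gamma]\ \text{ for one }(\gamma,u^p)\in\xi.$$
In choosing representatives, use a single $\gamma$ from each $G$-orbit of level functions.

*Spanning $\mathcal C$.* Every order comes from a level function. In $[F^\gamma_kg,\gamma]$, relation (C3) lets us move $k$ earlier. The result is $[F_k^\gamma g,\gamma-T1_{\{k\}}]$ if $\gamma(k)>T$. Otherwise $k$ reaches the front and the symbol is zero by (C2). Induction on $\sum_k\gamma(k)$, together with (C1), proves that our symbols span.

*Spanning $\mathcal D$.* Let $\mathcal D_\gamma\subset\mathcal D$ be the image of $\operatorname{Sym}_{G_\gamma}(m_\gamma\mathbf k[u]^{G_\gamma})$. For the smallest level function, $\mathcal D_\gamma=\mathcal D$. If $\gamma$ has a gap larger than $T$, let $K$ be the set of elements above the gap. Then $q_K$ divides $m_\gamma$ and $G_\gamma\subset G_K$, so $\mathcal D_\gamma=0$. It therefore suffices to show
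$$\mathcal D_\gamma\subset\operatorname{span}\{f_\xi\}+\sum_{K\ne\emptyset}\mathcal D_{\gamma+T1_K}.\tag{4.1}$$

Put $F_K=\prod_{k\in K}F_k^\gamma$. Consider the elements $F_Ku^p$, where $K\subset U$ and $p_k<\deg_{u_k}F^\gamma_k$ for $k\notin K$. In the lexicographic order with later variables dominant, every monomial is the leading monomial of exactly one of them. So they form a basis of $\mathbf k[u]$ permuted by $G_\gamma$, and their orbit sums span $\mathbf k[u]^{G_\gamma}$.

Orbit sums with $K=\emptyset$ contribute elements $f_\xi$. For $K\ne\emptyset$, put $\gamma'=\gamma+T1_K$. The contribution has the form $\operatorname{Sym}_{G'}(m_\gamma F_Ku^p)$ with $G'\subset G_\gamma\cap G_K\subset G_{\gamma'}$. Since $m_{\gamma'}$ divides $m_\gamma F_K$, it lies in $\mathcal D_{\gamma'}$. This proves (4.1).

*The matrix.* We have
$$\langle m_\gamma f;g,\gamma'\rangle=\operatorname{Res}_{\gamma'}\Big(fg\Big/\prod_kF_k^\gamma\Big).$$
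Suppose this is nonzero. By (Res 1), for each $k$ there is $j\in U\cup\{0\}$ with $\gamma'(j)<\gamma'(k)$ and $|\gamma(k)-\gamma(j)|\le T$.

We claim that $\gamma(k)\leq\gamma'(k)$ for all $k$. By induction on $\gamma'(k)$,
$$\gamma(k)\le\gamma(j)+T\le\gamma'(j)+T<\gamma'(k)+T,$$
and the congruence modulo $T$ gives the claim.

So the matrix is block triangular, with blocks indexed by orbits of level functions and ordered by $\sum_k\gamma(k)$. The diagonal block at $\gamma$ pairs the orbit-sum basis of the invariants $E_\gamma^{G_\gamma}$ with the monomial basis of the coinvariants $(E_\gamma)_{G_\gamma}$. It is invertible, because the residue pairing on $E_\gamma$ is perfect and $G_\gamma$-invariant. ∎

## 5. Spanning sets at $t=0$

At $t=0$ we have $c_{kl}=1$ on equal colors. Accordingly, set $Q_{ii}=1$.

A *colored partition* $\pi$ of $\alpha$ is a multiset of pairs $(i_j,m_j)\in I\times\mathbb Z_{>0}$ with $\sum_j m_j\, i_j=\alpha$. Let $\#\pi$ be its number of parts. Apply §4 to the set $U$ of parts, with the pairs $(i,m)$ as types and
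$$q_{0k}=a_{i_k}(u_k),\qquad q_{jk}=Q_{i_ji_k}(u_j,u_k)^{\min(m_j,m_k)}.$$
Denote the resulting objects by $G_\pi$, $\mathcal C_\pi$, $\mathcal D_\pi$, $\Xi_\pi$ and $\langle\ ;\ \rangle_\pi$.

An ordering $\mathbf c$ of the parts divides $\{1,\dots,n\}$ into consecutive *blocks* of sizes $m_1,\dots,m_N$, where $N=\#\pi$. It determines the word $\nu(\mathbf c)=i_1^{m_1}\cdots i_N^{m_N}$. Let $\operatorname{In}(\mathbf c)$ be the set of $k$ such that $k$ and $k+1$ lie in the same block. Put
$$\tau_{\mathbf c}=\Big(\prod_{k\in\operatorname{In}(\mathbf c)}\tau_k\Big)e(\nu(\mathbf c)),$$
with the factors in increasing order. We regard $g\in\mathbf k[u]$ as a polynomial in $x$ by replacing $u_j$ with one variable from the $j$-th block.

**Proposition 5.1.** *The assignment $[g,\mathbf c]\mapsto g\tau_{\mathbf c}$ defines a surjection $\bigoplus_\pi\mathcal C_\pi\to\operatorname{Tr}(\bar H_0)$.*

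*Proof.* We use cyclic shifts, as in [GP]. We show by descending induction on $m$ that the cocenter is spanned by elements $f\tau_wy$. Here $f\in\mathcal P_0$, $w\in\mathfrak S_m$, and $y$ is a product of distinct $\tau_k$ with $k\ge m$, in increasing order.

If $w\notin\mathfrak S_{m-1}$, write $w=w's_{m-1}w''$ with $w',w''\in\mathfrak S_{m-1}$ and lengths adding. The element $\tau_{w''}$ commutes with $y$, so it can be moved cyclically to the front. This completes the inductive step.

In the cocenter, $f'f\tau_w=w(f')f\tau_w$ for all $f'\in\mathcal P_0$. Hence the class of $f\tau_we(\nu)$ vanishes unless $\nu$ is constant on the cycles of $w$. It also depends only on the polynomial obtained from $f$ by identifying the variables in each cycle. So the classes $g\tau_{\mathbf c}$ span.

Relations (C1) and (C2) are clear. For blocks of equal color, (C3) is conjugation by a permutation.

It remains to prove (C3) for neighboring blocks of different colors. Call their elements $A_1,\dots,A_m$ and $A'_1,\dots,A'_{m'}$, and let $Q$ be the corresponding polynomial in their two variables. By symmetry, it suffices to prove the relation with $Q^{m'}$ in place of $Q^{\min(m,m')}$. If $m=m'=1$, it follows by writing $Q=\tau_k^2$ and moving one factor cyclically. Assume $mm'>1$.

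Encode an interleaving of the two blocks by
$$\kappa=\{(k,l):A'_l\text{ precedes }A_k\}\subset[1,m]\times[1,m'].$$
Let $w_\kappa$ be the permutation of positions given by $A_k\mapsto A_{k+1}$ and $A'_l\mapsto A'_{l+1}$ cyclically, together with the cycles of the other blocks. Let $z_\kappa(g)$ be the class of $g\tau_{w_\kappa}$ on the interleaved word.

Put $\rho(k,l)=(k+1,l+1)$, again cyclically. Counting inversions gives
$$\ell(w_\kappa)=\ell(w_\emptyset)+2\operatorname{ex}(\kappa),\qquad \operatorname{ex}(\kappa)=\#\{y\in\kappa:\rho(y)\notin\kappa\}.$$

Suppose $\kappa$ and $\kappa'$ differ by one pair. Then $w_{\kappa'}=sw_\kappa s$ for a simple reflection $s$, and $w_{\kappa'}\ne w_\kappa$ because $mm'>1$.

- If $\ell(w_{\kappa'})=\ell(w_\kappa)+2$, then $\tau_{w_{\kappa'}}=\tau_s\tau_{w_\kappa}\tau_s$. So $z_{\kappa'}(g)=z_\kappa(Qg)$.
- If the lengths are equal, the exchange condition shows that $sw_\kappa$ or $w_\kappa s$ is shorter than $w_\kappa$. A cyclic shift then gives $z_{\kappa'}(g)=z_\kappa(g)$.

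Therefore $z_\kappa(Q^{m'-\operatorname{ex}(\kappa)}g)$ is constant along any path of interleavings on which $\operatorname{ex}\le m'$.

List all pairs $(k,l)$ in decreasing lexicographic order of $(k-l,k)$. The initial segments of this list are interleavings, and they form a path between the two block orders. If $k<m$, then $\rho(k,l)$ precedes $(k,l)$ in the list. So only pairs with $k=m$ contribute to $\operatorname{ex}$, and $\operatorname{ex}\le m'$ along the path. Since $\operatorname{ex}=0$ at both ends, (C3) follows. ∎

We turn to $B_0$. Fix a word $\nu$ with stabilizer $W$. At $t=0$ we have $r^\lambda r^\mu\in\mathbf k[x]r^{\lambda+\mu}$, so Proposition 2.3 gives
$$A_0=\Big(\bigoplus_\lambda\mathbf k[x]\,r^\lambda\Big)^W.$$
For $h\in\mathbf k[x]^{W_\lambda}$, write $\Sigma(hr^\lambda)=\sum_{w\in W/W_\lambda}w(hr^\lambda)$.

Suppose all $\lambda_k\ge-1$. Call $k$ a *head* if $\lambda_k\ge0$, and a *tail* otherwise. The *shape* of $\lambda$ is the multiset of pairs $(\nu_k,\lambda_k+1)$, with $k$ a head. It is a colored partition of $\alpha$ exactly when $\lambda$ sums to zero on each color.

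For $\lambda$ of shape $\pi$, identify its heads with the parts of $\pi$, and put
$$M_\pi(f)=\Sigma(fr^\lambda),\qquad f\in\mathbf k[u]^{G_\pi}.$$
This element of $A_0$ is independent of the choices of $\lambda$ and $\nu$.

**Proposition 5.2.** *The elements $M_\pi(f_\xi)$, for all $\pi$ and all $\xi\in\Xi_\pi$, span $B_0$.*

*Proof.* Let $B^{\le N}\subset B_0$ be spanned by all $\Sigma(hr^\lambda)$ such that the shape of $\lambda$ is a colored partition of $\alpha$ with at most $N$ parts. Taking $\lambda=0$ shows that $B^{\le n}=B_0$. Fix $\lambda$ of shape $\pi$, with $\#\pi=N$.

*Step 1: removing tail variables.* Fix a color $i$, and extend scalars to $\mathbf k[\varepsilon]/(\varepsilon^{n+1})$. The substitution $X_k\mapsto(1+\varepsilon x_k)X_k$, for $k$ of color $i$, is a degree-preserving automorphism of $A_0$. It fixes $S_0$, which surjects onto $B_0$. So it acts trivially on $B_0$.

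Thus, for $h\in\mathbf k[x]^{W_\lambda}$,
$$\Sigma\Big(hr^\lambda\prod_{\text{tails of color }i}(1+\varepsilon x_k)\Big)\equiv\Sigma\Big(hr^\lambda\prod_{\text{heads of color }i}(1+\varepsilon x_k)^{\lambda_k}\Big)\pmod{\mathfrak a_0}.$$
Comparing coefficients replaces each elementary symmetric function of the tails by a $G_\pi$-invariant polynomial in the heads. Repeating this, every $\Sigma(hr^\lambda)$ becomes congruent to some $M_\pi(f)$.

*Step 2: the relations of $\mathcal D_\pi$.* Let $K$ be a nonempty set of heads. Put $\mu=\sum_{k\in K}m_k1_{\{k\}}$ and $\mu'=\lambda-\mu$. Thus $\mu'$ equals $-1$ on $K$ and on the tails. Comparing exponents gives
$$r^\mu r^{\mu'}=q_K\,r^\lambda.$$
Indeed, $b_k$ acquires one extra factor for each $k\in K$. For $k\in K$ and a head $l\notin K$, each of $c_{kl}$ and $c_{lk}$ acquires $\min(m_k,m_l)$ extra factors. Every other pair has equal entries in $\mu$ or in $\mu'$, and acquires none.

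Let $h$ and $h'$ be $G_K$-invariant polynomials, in the variables of $K$ and of the other heads respectively. Such products $hh'$ span $\mathbf k[u]^{G_K}$. The product $\Sigma(hr^\mu)\Sigma(h'r^{\mu'})$ lies in $\mathfrak a_0$.

Each exponent $w\mu+w'\mu'$ in this product has entries at least $-1$ and sums to zero on each color. Its set of heads is the union of the support of $w\mu$ and the heads of $w'\mu'$. Terms where these two sets meet lie in $B^{\le N-1}$. The remaining terms sum to $M_\pi(\operatorname{Sym}_{G_K}(q_Khh'))$.

Hence the maps $M_\pi$ induce a surjection $\bigoplus_{\#\pi=N}\mathcal D_\pi\to B^{\le N}/B^{\le N-1}$. Now apply Lemma 4.1. ∎

## 6. The pairing

Let $\mathbf c$ have $N$ blocks, and work on the word $\nu(\mathbf c)$. By (2.2), the identity coefficient of $\tau_{\mathbf c}\in H$ is $\prod_{k\in\operatorname{In}(\mathbf c)}t/(x_{k+1}-x_k)$. So for $f\in S_0\subset S$ and $g\in\mathbf k[x]$,
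$$\operatorname{tr}(fg\tau_{\mathbf c})\equiv t^{n-N}\phi_{\mathbf c,g}(f)\pmod{t^{n-N+1}},\qquad \phi_{\mathbf c,g}(f)=\operatorname{Res}\frac{fg\,\omega_0}{\prod_{k\in\operatorname{In}(\mathbf c)}(x_{k+1}-x_k)}.\tag{6.1}$$

Since $\mathbf k$ is torsion-free, we may compute these values in $\mathbf k\otimes\mathbb C$. We do so for the rest of this section. Let $|_{\mathbf c}$ denote the substitution $x_k=u_j$ for all $k$ in the $j$-th block, and put
$$\psi_{\mathbf c,g}(f)=\operatorname{Res}\big((fg\,\omega_0)|_{\mathbf c}\big).$$
Explicitly,
$$\omega_0|_{\mathbf c}=\prod_ja_{i_j}(u_j)^{-m_j}\prod_{j<l}Q_{i_ji_l}(u_j,u_l)^{-m_jm_l}.$$

**Lemma 6.1.** *The functional $\phi_{\mathbf c,g}-(m_1\cdots m_N)^{-1}\psi_{\mathbf c,g}$ is a linear combination of functionals $\psi_{\mathbf c',g'}$ in which $\mathbf c'$ has more than $N$ blocks.*

*Proof.* Let $\Phi=\sum_p\Phi_px^p$ be a symmetric Laurent series in $x_1^{-1},\dots,x_m^{-1}$. Then
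$$\operatorname{Res}\frac{\Phi}{\prod_{k<m}(x_{k+1}-x_k)}=\sum_p\Phi_p,$$
where the sum is over $p$ with total $-1$ and $p_k+\dots+p_m\ge0$ for all $k\ge2$.

The cycle lemma [Ra] says that an integer sequence with sum $1$ has exactly one cyclic rotation whose partial sums are all positive. Applying it to $-p$ shows that the sum above equals $\frac1m\operatorname{Res}\Phi(u,\dots,u)$.

If $g$ is symmetric within each block, apply this identity block by block, starting from the last. It gives $\phi_{\mathbf c,g}=(m_1\cdots m_N)^{-1}\psi_{\mathbf c,g}$.

In general, $g$ differs from its blockwise average by an element $\sum_{k\in\operatorname{In}(\mathbf c)}(x_{k+1}-x_k)g_k$. The $k$-th term vanishes under $|_{\mathbf c}$, and it contributes $\phi_{\mathbf c',g_k}$, where $\mathbf c'$ splits one block at $k$. Descending induction on $N$ finishes the proof. ∎

**Lemma 6.2.** *Let $z\in S_0$ satisfy $z\equiv M_\pi(f)$ modulo $\mathfrak a_0$. Let $\mathbf c$ have $N\ge\#\pi$ blocks. Then*
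$$\phi_{\mathbf c,g}(z)=\begin{cases}(-1)^{n-N}\langle f;g|_{\mathbf c},\mathbf c\rangle_\pi&\text{if $\mathbf c$ is an ordering of $\pi$},\\0&\text{otherwise.}\end{cases}$$

*Proof.* We first extend $\psi_{\mathbf c,g}$ to $A_0$. Let $\zeta_j$ be a primitive $m_j$-th root of unity. Extend $|_{\mathbf c}$ by sending the variables $X_k$ of the $j$-th block to
$$Y_j,\ \zeta_jY_j,\ \dots,\ \zeta_j^{m_j-1}Y_j.$$
Define $\psi_{\mathbf c,g}$ on $A_0$ by the same formula as before, taking the constant term in $Y$ before the residue.

*The extension kills $\mathfrak a_0$.* Let $y$ be a minuscule generator and $y'\in A_0$. By $W$-invariance, $y|_{\mathbf c}$ is unchanged by $Y_j\mapsto\zeta_jY_j$. So the terms of $y$ whose exponent is not constant on blocks cancel.

Write $\bar\lambda\in\mathbb Q^N$ for the vector of block averages of $\lambda$. The constant term of $(yy')|_{\mathbf c}$ is then a polynomial combination of terms $(r^\lambda r^\mu)|_{\mathbf c}$ with $\bar\lambda=-\bar\mu=\pm1_K$, where $K$ is a nonempty set of blocks.

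By convexity, $r^\lambda|_{\mathbf c}$ contains $a_{i_j}(u_j)$ with exponent at least $m_j\bar\lambda_j^+$. For $i_j\neq i_l$, it contains $P_{i_ji_l}(u_j,u_l)$ with exponent at least $m_jm_l(\bar\lambda_j-\bar\lambda_l)^+$. The same holds for $\mu$. Hence $(r^\lambda r^\mu)|_{\mathbf c}$ is divisible by
$$\prod_{j\in K}a_{i_j}(u_j)^{m_j}\prod_{j\in K,\ l\notin K}Q_{i_ji_l}(u_j,u_l)^{m_jm_l}.$$
Its residue against $(g\,\omega_0)|_{\mathbf c}$ vanishes, by (Res 1) applied to the first block in $K$. Thus $\psi_{\mathbf c,g}(z)=\psi_{\mathbf c,g}(M_\pi(f))$.

*Evaluation.* A vector $\lambda$ of shape $\pi$ contributes to the constant term only if it sums to zero on each block. Each block then contains a head. Since $N\ge\#\pi$, each block contains exactly one head, with entry $m_j-1$. In particular, $\mathbf c$ must be an ordering of $\pi$.

In that case there are $m_1\cdots m_N$ such vectors $\lambda$. For each of them, $X^\lambda|_{\mathbf c}=\prod_j(-1)^{m_j-1}=(-1)^{n-N}$. The exponent of $a_{i_j}(u_j)$ in $r^\lambda|_{\mathbf c}$ is $m_j-1$. For $i_j\ne i_l$, the exponent of $P_{i_ji_l}(u_j,u_l)$ is
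$$m_j(m_l-1)+(m_j-m_l)^+=m_jm_l-\min(m_j,m_l).$$
Therefore $(r^\lambda\omega_0)|_{\mathbf c}=(-1)^{n-N}/q$, and
$$\psi_{\mathbf c,g}(z)=(-1)^{n-N}m_1\cdots m_N\,\langle f;g|_{\mathbf c},\mathbf c\rangle_\pi.$$
We have also shown that $\psi_{\mathbf c',g'}(z)=0$ whenever $\mathbf c'$ has more than $\#\pi$ blocks. Lemma 6.1 now gives the result. ∎

The exact cancellation of $m_1\cdots m_N$ between these two lemmas is the reason Theorem A holds in every characteristic.

## 7. Proof of Theorem A

From now on, primes denote the deformed algebras $H',\bar H',A',B'$, and unprimed letters denote the plain ones.

*The deformed algebra.* Let $\Xi=\bigsqcup_\pi\Xi_\pi$. For $\xi\in\Xi_\pi$, choose $z_\xi\in S$ with the same image in $B'_0$ as $M_\pi(f_\xi)$. Put $y_\xi=g_\xi\tau_{\mathbf c}\in H'$, where $\mathbf c$ is the order $\prec_\xi$.

By Propositions 2.4, 5.1 and 5.2 and Nakayama's lemma, the $z_\xi$ span $B'\otimes O$ and the $y_\xi$ span $\operatorname{Tr}(\bar H')\otimes O$. By (6.1),
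$$\operatorname{tr}(z_\eta y_\xi)=t^{\,n-\#\pi}\,\Gamma_{\eta\xi}(t)\qquad(\xi\in\Xi_\pi)$$
for a square matrix $\Gamma(t)$ over $\mathbf k[t]$.

By Lemma 6.2, $\Gamma(0)$ is block triangular when the colored partitions are ordered by their number of parts. Up to sign, its diagonal blocks are the invertible matrices of Lemma 4.1. So $\Gamma(t)$ is invertible over $O$.

It follows that, over $O[t^{-1}]$, both spanning sets are bases and the pairing between $B'$ and $\operatorname{Tr}(\bar H')$ is perfect. Let $L'$ be any commutative $O[t^{-1}]$-algebra. By Proposition 3.1, the map $z\mapsto\operatorname{tr}(z\,\cdot)$ identifies $Z(\bar H'\otimes L')$ with the dual of $\operatorname{Tr}(\bar H')\otimes L'$. Hence the natural map is an isomorphism:
$$B'\otimes_{\mathbf k[t]}L'\ \xrightarrow{\ \sim\ }\ Z(\bar H'\otimes_{\mathbf k[t]}L').\tag{7.1}$$

*Removing the loops.* Let $L$ be the localization of $\mathbf k[t]$ at all polynomials whose coefficients generate the unit ideal. It contains $O[t^{-1}]$. It is faithfully flat over $\mathbf k$, since no inverted element lies in $\mathfrak p[t]$ for a prime $\mathfrak p\subset\mathbf k$.

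Let $\delta\in S[t]$ have components
$$\prod_{k\ne l,\ \nu_k=\nu_l}(x_k-x_l+t).$$
Once $\delta$ is inverted, the deformed and plain $p_{kl}$ differ by units. Comparing generators gives
$$H'[\delta^{-1}]=R_\alpha[t][\delta^{-1}],\qquad A'[\delta^{-1}]=A[t][\delta^{-1}],$$
compatibly with the ideals $J$ and $\mathfrak a$.

Now $\delta$ is monic in $t$, and $B$ is finite over $\mathbf k$. So $B[t]/(\delta)$ is finite over $\mathbf k$, and in $B[t]$ the element $\delta$ divides a monic polynomial from $\mathbf k[t]$. Thus $\delta$ is already invertible in $B\otimes_{\mathbf k}L$, and hence in $R^\Lambda_\alpha\otimes_{\mathbf k}L$. Consequently
$$(B'\otimes_{\mathbf k[t]}L)[\delta^{-1}]=B\otimes_{\mathbf k}L,\qquad(\bar H'\otimes_{\mathbf k[t]}L)[\delta^{-1}]=R^\Lambda_\alpha\otimes_{\mathbf k}L.\tag{7.2}$$

Let $\mathbf k'$ be any commutative $\mathbf k$-algebra. Take $L'=L\otimes_{\mathbf k}\mathbf k'$ in (7.1), and invert $\delta$. The center of a finitely generated algebra is the common kernel of finitely many commutator maps. So it commutes with flat base change and with central localization. By (7.2), the map
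$$B\otimes\mathbf k'\longrightarrow Z(R^\Lambda_\alpha\otimes\mathbf k')$$
becomes an isomorphism after the faithfully flat extension $\mathbf k'\to L'$. It is therefore an isomorphism.

Every datum is obtained from the universal one by such a base change, and $B$ commutes with base change by Proposition 2.3. This proves (1), (2), and base change for the center. The cocenter always commutes with base change.

Finally, (7.2) shows that $B\otimes L$ and $\operatorname{Tr}(R^\Lambda_\alpha)\otimes L$ are obtained from free $L$-modules by inverting the operator $\delta$. They are therefore flat over $L$. By faithful flatness, $B$ and $\operatorname{Tr}(R^\Lambda_\alpha)$ are flat over $\mathbf k$. They are finitely generated and $\mathbf k$ is noetherian, so they are projective. This proves (3). ∎

## 8. Proofs of the corollaries

*Proof of Corollary B.* The ring $S$ is nonnegatively graded, and its degree zero part is the ground field. Its nonzero graded quotient $Z(R^\Lambda_\alpha)$ therefore has no idempotents other than $0$ and $1$.

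For the second claim, take as ground ring the domain generated over $\mathbb Z$ by the coefficients of generic homogeneous $Q_{ij}$ and the inverses of the leading ones, all in degree zero. By Theorem A(3), each graded piece of the center is projective and commutes with base change. Its rank is constant because the ground ring is a domain. ∎

*Proof of Corollary C.* Let $\mathcal A$ be the convolution algebra of [BFN] with integer coefficients. Its Schubert filtration has the torsion-free subquotients $\mathbf k[x]^{W_\lambda}$, so $\mathcal A$ embeds in its complexification.

Under abelianization, a class with leading part $h$ on the orbit of $\lambda$ maps to $\pm\sum_{w\in W/W_\lambda}w(hr^\lambda)$ plus terms from smaller orbits. There are no further terms when $\lambda$ is minuscule [BFN, §§5–6]. So the image of $\mathcal A$ contains $A$. By Proposition 2.3 and induction on the filtration, it equals $A$.

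The ring $H^*(\mathfrak M;\mathbb Z)$ is a free abelian group concentrated in even degrees [Na, Theorem 7.3.5]. It is generated by tautological Chern classes [MN]. By the Leray–Hirsch theorem, $H^*_F(\mathfrak M;\mathbb Z)$ is a torsion-free quotient of $S$. By Theorem A, so is $B$.

After tensoring with $\mathbb C$, the two quotient maps have the same kernel. This is the main theorem of [OA]. For trivial $F$ it also follows from our Theorem A and [HMSW, Theorem A(1)], which identifies $H^*(\mathfrak M;\mathbb C)$ with the image of $S\otimes\mathbb C$ in the center. Since both quotients are torsion-free, the kernels agree over $\mathbb Z$. Theorem A(2) gives the remaining isomorphism. ∎
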